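# Dynamic Maximal Matching against an Adaptive Adversary: A Stable-Cover Approach

Claude

*Autonomous unpublished manuscript*

## Abstract

In 2011, Baswana, Gupta and Sen showed how to maintain a maximal matching of a fully dynamic $n$-vertex graph in $O(\log n)$ amortized update time. Their analysis needs the updates to be chosen without looking at the matching. Against an *adaptive* adversary, who does look, the best known bound is $n^{1/2+o(1)}$, due to Chuzhoy, Khanna and Song.

We break the $\sqrt n$ barrier. For every constant $\epsilon>0$, we give a randomized algorithm with amortized update time $O(n^{1/3+\epsilon})$ against an adaptive adversary, in general graphs.

The algorithm runs the anti-reset cascade of Kaplan and Solomon, which was designed for sparse graphs, on graphs that may be dense. Whenever the cascade gets stuck, it exposes a dense subgraph. We turn part of this subgraph into a *cluster*, in which the matching changes often but the set of matched vertices changes rarely. The rest of the graph is sparse and is handled by edge orientations.

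## 1 Introduction

### 1.1 Oblivious and adaptive adversaries

A graph on $n$ vertices starts empty and undergoes edge insertions and deletions. After each update we must hold a *maximal* matching, that is, one in which no edge joins two free vertices. An *oblivious* adversary fixes the updates in advance. An *adaptive* adversary sees the current matching before choosing the next update.

The oblivious case is well understood. The amortized bound $O(\log n)$ of [BGS11] was improved to $O(1)$ in [Sol16]. These algorithms match a vertex to a random one of many neighbors, so that many deletions pass before the chosen edge is hit. An adaptive adversary deletes that edge at once.

For a long time the best adaptive bound was $O(\sqrt m)$ for graphs with $m$ edges [NS13], which is linear in $n$ for dense graphs. The first sublinear bounds were obtained in [BBKS25]: $\tilde O(n^{8/9})$ deterministically, and $\tilde O(n^{3/4})$ with randomization. The current record, with or without randomization, is the deterministic $n^{1/2+o(1)}$ bound of [CKS26].

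### 1.2 Sparse graphs and edge orientations

Graphs of small arboricity $\alpha$ are easier, because their edges can be kept oriented with outdegree $O(\alpha)$ [BF99]. We use two ideas from the work of Kaplan and Solomon [KS18] on such orientations.

The first is the paradigm behind their *flipping game*, which generalizes the matching algorithm of [NS13]. A vertex reports changes in its status only to its out-neighbors. It keeps a record of its in-neighbors, and inspects its out-neighbors on demand. A change then costs only the outdegree, however large the degree is.

The second is the *anti-reset cascade*, which builds on [AMZ97]. One chooses a subgraph and repeatedly lets a vertex with few remaining edges take all of them as outgoing edges.

Both ideas assume sparsity, and the resulting bounds for maximal matching are at least linear in $\alpha$. They give nothing for dense graphs. See App. A for more related work.

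**The main question.**

**Question 1.** *Can a maximal matching of a general graph be maintained against an adaptive adversary in amortized time $O(n^{1/2-c})$, for some constant $c>0$?*

**Our contribution.** We answer Question 1 affirmatively, for every $c<1/6$ (Theorem 3.3).

The expensive event in a dense graph is a vertex becoming free, since its neighbors then have to be examined. We cannot stop the adversary from deleting matched edges, so we make sure that these deletions rarely free anyone.

In Section 2 we find, inside any subgraph of large minimum degree, a cluster of $s$ vertices with degrees about $d$. It keeps most of its vertices perfectly matched through nearly $sd$ deletions, and it takes no vertex back after releasing it. A deleted matched edge is replaced by rotating a short alternating cycle. To ensure that such cycles exist, we keep the cluster close to a regular expander.

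In Section 3 we run the anti-reset cascade with no promise on the arboricity, and extract a cluster whenever it gets stuck. We do this at two thresholds, $n^{2/3}$ and $n^{1/3}$. Reporting along out-edges lets a vertex enter or leave a cluster of the second kind without scanning its neighbors.

Our algorithm is randomized and its bound is amortized. It does not improve the deterministic bound of [CKS26], and polylogarithmic update time against an adaptive adversary remains open.

**Conventions.** Fix a constant $0<\sigma\le1/150$, let $g=n^\sigma$, and assume that $n$ is large. We write $\hat O(x)$ for $x\cdot g^{O(1)}$, where the exponent does not depend on $\sigma$. Factors of $n^{o(1)}$ are at most $g$.

"With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. Update sequences have polynomial length, so we may assume that all events shown to hold w.h.p. do hold. Arithmetic operations on weights take unit time.

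## 2 Robust Clusters

Throughout this section, $F$ is a graph with $m$ edges, minimum degree greater than $\delta\ge n^{1/3}$, and maximum degree at most $D$. We extract a nearly regular weighted subgraph of $F$ (Section 2.1), keep it regular and expanding under deletions (Section 2.2), and maintain a perfect matching in it (Section 2.3).

### 2.1 From a dense subgraph to a regular one

Take a bipartite subgraph of $F$ with at least $m/2$ edges. Group the vertices of each side by their degree in $F$, using the ranges $(2^{i-1},2^i]$. Some group on one side and some group on the other are joined by $\Omega(m/\log^2n)$ edges. Call these groups $L$ and $R$, and let $d\le b$ be the upper ends of their respective ranges. Then
$$\delta<d\le b\le 2D,\qquad |L|\le 4m/d,\qquad |R|\le 4m/b .$$

Keep only the edges between $L$ and $R$. Repeatedly delete vertices of $L$ with fewer than $d/g$ edges and vertices of $R$ with fewer than $b/g$ edges. This removes at most $8m/g$ edges, so the remaining graph $J$ has at least $m/g$ edges.

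Sample each vertex $v$ of $J$ independently with probability $\deg_J(v)/b$. Give each edge $uv$ between sampled vertices the weight
$$\frac{b}{\deg_J(u)\deg_J(v)}\in\Big[\frac1d,\frac{g^2}{d}\Big].$$
This weighted graph is the initial cluster. Let $s$ be its number of vertices.

**Lemma 2.1.** *W.h.p., $s\ge m/(2gD)$ and $s\ge d/g^2$. Moreover, every sampled vertex has weighted degree $1\pm O(g\sqrt{\log n/d})$ and at most $2d$ edges.*

*Proof.* The expectation of $s$ is $2|E(J)|/b\ge m/(gD)$. It is also at least $2d/g^2$, since $J$ has at least $d/g$ vertices in $R$, each of degree at least $b/g$.

Each neighbor in $J$ of a sampled vertex $v$ contributes $1/\deg_J(v)$ in expectation to the weighted degree of $v$. These contributions are independent and at most $g^2/d$. Chernoff bounds now give the claims on $s$ and on the weighted degrees. The last claim follows because every weight is at least $1/d$. ∎

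### 2.2 Staying regular under deletions

A graph is a *$\phi$-expander* if every cut has at least $\phi$ times as many edges as the smaller of the degree sums of its two sides. We use the following result.

**Theorem 2.2 ([HKPW23]).** *Given $\phi\in(0,1)$ and a graph with $m'$ edges that undergoes adaptively chosen edge deletions, one can w.h.p. maintain a partition of the vertices into classes that induce $\phi$-expanders. The partition is only ever refined. The total number of edges that ever join different classes is at most $\phi\,(m')^{1+o(1)}$, and the total time is $(m')^{1+o(1)}/\phi^2$.*

Discarding every vertex that has lost too many edges could set off an unbounded cascade. Instead, such a vertex tosses a coin. It is either discarded or has its weights scaled up, so that its neighbors lose nothing in expectation.

Let $\phi=g^{-4}$ and $\eta=g^{-16}$, and let $\Lambda$ be a sufficiently large constant. Vertices and edges that have not been discarded are *live*. We run Theorem 2.2 on the graph of live edges. Each live vertex $v$ has:

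- a *multiplier* $x_v$, initially $1$;
- a *debt* $a_v$, initially $0$;
- a *scale* $\lambda_v$, initially $1$.

The weight $w_{uv}$ of a live edge is its initial weight times $x_ux_v$. Let $y_v=\sum_u w_{uv}/\lambda_v$, summing over live edges.

To *lose* an edge $uv$ means to discard it, add $w_{uv}/\lambda_u$ to $a_u$, and add $w_{uv}/\lambda_v$ to $a_v$. A live edge that the adversary deletes is lost. Initially, and after each deletion, we repeatedly apply the first applicable rule below.

1. If $x_v>\Lambda$, lose all edges of $v$ and discard $v$.
2. If $a_v\ge\eta$, then $v$ *tosses*. With probability $\eta$, discard $v$ and its edges, creating no debt. Otherwise set $x_v\leftarrow x_v/(1-\eta)$ and $a_v\leftarrow(a_v-\eta)/(1-\eta)$.
3. If a live edge joins different classes of the partition, lose it.
4. Call the connected components of the live graph *parts*. Suppose that a part has more vertices on one side than on the other, and let $N$ be the size of the larger side. Discard a uniformly random vertex of that side, the *victim*, creating no debt. Multiply the scales on the smaller side by $1-1/N$. If they drop below $1/2$, discard the entire part.

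A state is *calm* if Rules 1–3 do not apply, and *settled* if no rule applies. Parts only split, so all vertices on one side of a part have the same scale. Debts are never negative. Multipliers never exceed $2\Lambda$, so all weights lie between $1/d$ and $\omega:=4\Lambda^2g^2/d$.

**Lemma 2.3.** *W.h.p., $|y_v+a_v-1|\le\eta$ for every live vertex $v$ at all times.*

*Proof.* Follow $Z=(y_v+a_v-1)/x_v$ until $v$ is discarded. Losing an edge moves the same amount from $y_v$ to $a_v$. When $v$ survives a toss, both $y_v+a_v-1$ and $x_v$ are divided by $1-\eta$. Hence $Z$ changes only in the following two ways.

*A neighbor $u$ tosses.* The weight $w_{uv}$ drops to $0$ with probability $\eta$, and is otherwise divided by $1-\eta$. The change in $Z$ has mean $0$, magnitude $O(\omega)$ and variance $O(\eta\omega^2)$. There are at most $2d$ neighbors, and each tosses $O(1/\eta)$ times.

*A victim $z$ is drawn, with $v$ on the smaller side.* All neighbors of $v$ are among the $N$ candidates. Put $w_{zv}=0$ if $z$ is not a neighbor. Then $y_v$ changes by
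$$\frac{\frac1N\sum_u w_{uv}-w_{zv}}{\lambda_v(1-1/N)}.$$
This has mean $0$, magnitude $O(\omega)$ and variance $O(d\omega^2/N)$. The values $1/N$ sum to $O(1)$ over all such draws, because $\lambda_v$ stays at least $1/4$.

Thus $Z$ is a martingale, whatever the adversary does. Its increments are $O(\omega)$ and its total conditional variance is $O(d\omega^2)$. By Lemma 2.1 and Freedman's inequality [Fre75], w.h.p. $|Z|=O(g^2\sqrt{\log n/d})$ throughout. Since $d\ge g^{50}$, this is less than $\eta/(2\Lambda)$. ∎

**Lemma 2.4.** *In every calm state:*

*(i) every live vertex has $1-2\eta\le y_v\le1+\eta$, and has at least $d/g^3$ live edges;*

*(ii) every part is a $\phi$-expander;*

*(iii) in every part $P$, each of the two scales is at least $1-4\eta$ times the other, and the sizes of the two sides differ by $O(\eta|P|)$.*

*Proof.* The bounds on $y_v$ follow from Lemma 2.3 and $0\le a_v<\eta$. So $v$ has weighted degree at least $1/3$, and hence at least $1/(3\omega)\ge d/g^3$ edges. Item (ii) holds because no live edge joins different classes.

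For (iii), let $\lambda_L,\lambda_R$ be the two scales of a part. The ratio $\lambda_L/\lambda_R$ decreases only when a victim is drawn from $R$, at which point the side in $R$ is the larger one. Both sides have the same total weighted degree, so (i) gives $\lambda_L\ge(1-3\eta)\lambda_R$ before the draw. Also $N\ge d/g^3\ge1/\eta$, so $\lambda_L\ge(1-4\eta)\lambda_R$ afterwards. The other inequality is symmetric.

It follows that all weighted degrees in $P$ agree up to a factor $1+O(\eta)$. Therefore so do the sizes of the two sides. ∎

**Lemma 2.5.** *W.h.p., at most $s/2$ vertices are discarded as long as the adversary has deleted at most $sd/g^3$ edges.*

*Proof.* We bound the effect of each rule.

*Rule 1.* For the analysis, fix the outcomes of every vertex's tosses in advance. A vertex reaches Rule 1 only if it survives its first $k$ tosses, where $(1-\eta)^k<1/\Lambda$. These events are independent, so w.h.p. the rule applies at most $2s/\Lambda$ times. Each application gives the neighbors a total debt of at most $4$, since the weighted degree of the discarded vertex is at most $1+\eta$.

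*Total debt.* The cluster has at most $sd$ edges, so Rule 3 loses at most $g\phi sd=sd/g^3$ of them. Each edge lost to Rule 3 or to the adversary creates debt at most $4\omega$. Ignoring the debt that Rule 1 gives to the vertex it discards, the total debt ever issued is
$$A\le 8\omega sd/g^3+8s/\Lambda\le 9s/\Lambda .$$

*Rule 2.* Let $z_v$ be the sum of the debts issued to $v$ so far, each divided by the value of $x_v$ when it was issued. Then $\sum_v z_v\le A$. By induction on the steps,
$$a_v/x_v=z_v-(1-1/x_v).$$
Hence $v$ tosses for the $k$-th time only if $z_v\ge1-(1-\eta)^k$. When $z_v<1/2$, this implies $k\le2z_v/\eta$.

So at most $18s/(\Lambda\eta)$ tosses are made by vertices that have $z_v<1/2$ at the time. W.h.p. these tosses discard $O(s/\Lambda)$ vertices. All other tosses are made by a set of at most $2A$ vertices.

*Victims.* The *imbalance* of a part is the difference between the sizes of its sides. Let $I$ be the sum of the imbalances of all parts. In the first calm state, $I=O(\eta s)$. Between consecutive calm states:

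- a victim decreases $I$ by at least $1$;
- each vertex discarded by Rule 1 or 2 increases $I$ by at most $1$;
- splitting a part increases $I$ by at most twice the total imbalance of its pieces other than the largest.

A piece $P$ has imbalance $O(\eta|P|)$ by Lemma 2.4, and a vertex lies in a piece other than the largest at most $\log s$ times. So there are $O(s/\Lambda+\eta s\log s)=O(s/\Lambda)$ victims.

*Discarded parts.* Each victim increases $\sum_v(1-\lambda_v)$ by at most $1$, where discarded vertices keep their last scale. When a part is discarded, at least a third of its vertices have scale below $1/2$. Such parts therefore contain at most six vertices per victim in total.

Altogether $O(s/\Lambda)$ vertices are discarded, where the hidden constant does not depend on $\Lambda$. This is at most $s/2$ for large $\Lambda$. ∎

The rules take $\hat O(sd)$ time in total. Each vertex tosses $O(1/\eta)$ times, and each toss changes at most $2d$ weights. The weights at each vertex are kept in a balanced tree, so that an edge can be drawn by weight in $O(\log n)$ time. We track the parts with a dynamic connectivity structure [HLT01], moving the smaller side of each split to a new record. Scales are stored once per side of a part.

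### 2.3 Repairing the matching

In a settled state, the two sides of every part have equal sizes. For each part we keep a bijection $\mu$ from its vertices in $L$, called *nodes*, to its vertices in $R$. A node $u$ is *broken* if $u\mu(u)$ is not a live edge.

Initially $\mu$ is arbitrary. After each deletion we let the rules settle. Within each part, we then pair up arbitrarily the vertices that were separated from their partners. In both cases we finish by repairing the broken nodes one at a time. Each broken node after the initial ones can be charged to a discarded edge, so there are $O(sd)$ repairs in total.

Draw an arc $u\to u'$ between nodes whenever $u\mu(u')$ is a live edge. Given a simple directed cycle, we can *rotate* it by giving each of its nodes the partner of the next node. Afterwards no node on the cycle is broken. A repair thus amounts to finding a short cycle through a given node.

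**Random walks.** Consider a part with $N$ nodes. Let $W$ be $1+\eta$ times its larger scale, and put $Q(u,u')=w_{u\mu(u')}/W$. By Lemma 2.4, all row and column sums of $Q$ lie in $[1-7\eta,1]$.

In one *step* from $u$, we stay put with probability $1/2$, move to $u'$ with probability $Q(u,u')/2$, and fail with the remaining probability. Backward steps use $Q^T$. Let $\ell=\lceil g^{15}\rceil$.

**Lemma 2.6.** *In a settled state, for any bijection $\mu$ and any starting node, a walk of $\ell$ steps fails with probability $O(1/g)$. It ends at any given node with probability at most $(1+1/n)/N$. The same holds for backward walks.*

*Proof.* The failure probability is $O(\eta\ell)=O(1/g)$.

Add nonnegative entries to $Q$ to obtain a doubly stochastic matrix $\Pi$. Let $S$ be a set of at most $N/2$ nodes. By Lemma 2.4, at least $2\phi|S|d/g^3$ live edges leave $S\cup\mu(S)$. Each has weight at least $1/d$ and corresponds to an arc that enters or leaves $S$. Since $W\le2$, the symmetric chain $(\Pi+\Pi^T)/2$ has conductance at least $1/(2g^7)$. By Cheeger's inequality [SJ89], its spectral gap is at least $1/(8g^{14})$.

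For a row vector $f$ with sum zero, we have $\|f\Pi\|\le\|f\|$, and hence
$$\Big\|f\,\frac{I+\Pi}{2}\Big\|^2\le\frac{\|f\|^2+f\Pi f^T}{2}\le\Big(1-\frac1{16g^{14}}\Big)\|f\|^2 .$$
After $\ell$ steps of $(I+\Pi)/2$, every node therefore has probability $1/N\pm e^{-g/32}$. Replacing $\Pi$ by $Q$ can only decrease these probabilities. The backward case is symmetric. ∎

Forward and backward walks alone would need about $\sqrt N$ attempts to meet. We therefore store walks that lead almost all nodes into a small set.

**The funnel.** Let $K=\lceil n^{1/6}\rceil$ and $\theta=1/\log n$. Let $N$ be the number of nodes when the funnel is created; by Lemma 2.4, $N\ge K$. Let $h$ be the largest integer with $N\ge K^{h+1}$, so that $h\le5$. Let $T_0$ be any set of $K^h\lfloor N/K^h\rfloor$ nodes.

The funnel has sets $T_0\supseteq T_1\supseteq\dots\supseteq T_h$ with $|T_j|=|T_{j-1}|/K$. Thus $K\le|T_h|<K^2$. For $1\le j\le h$, *level $j$* stores, for some of the nodes $x\in T_{j-1}$, a walk from $x$ to $T_j$. At most $K$ of these walks end at any one node. A stored walk is *valid* if all its nodes are still in the part and all its arcs are still present. We check this whenever we use it.

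A *$j$-trial* from a node takes $\ell$ fresh random steps and then follows stored walks of levels $1,\dots,j$ in turn. It fails if the fresh walk fails or ends outside $T_0$, or if a required walk is missing or invalid.

To build level $j$, choose $T_j\subseteq T_{j-1}$ uniformly at random. For each $x\in T_{j-1}$ that is still in the part, run $r=\lceil K\log^3n\rceil$ independent $(j-1)$-trials from $x$. Store the first successful one that ends at a node of $T_j$ which is not yet *full*, meaning that fewer than $K$ stored walks of level $j$ end there. If there is no such trial, store nothing.

Backward walks are stored in the same way, using the same sets $T_j$. Since $h\le5$, all trials and stored walks have length $O(\ell)$.

A node is *disturbed* when it leaves the part, changes its partner, or has one of its edges discarded. A stored walk remains valid until one of its nodes is disturbed. Put $C=gK\ell$. Before each repair we apply the following schedule.

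- If $\theta|T_0|$ disturbances have occurred since the funnel was created, create it anew.
- Otherwise, find the smallest $j$ such that $\theta|T_{j-1}|/C$ disturbances have occurred since level $j$ was built. If there is one, rebuild levels $j,\dots,h$.

When a part splits, the larger side keeps the funnel and the smaller side gets a new one.

**Lemma 2.7.** *W.h.p. the following hold for $0\le j\le h$, in both directions, whenever $j$-trials are run.*

*(a) No node lies on more than $C$ stored walks of level $j$.*

*(b) A $j$-trial from any node ends at any given node of $T_j$ with probability at most $(1+O(\theta))/|T_j|$.*

*(c) A $j$-trial from any node succeeds with probability $1-O(\theta)$.*

*Proof.* The part has at least $(1-\theta)|T_0|$ nodes, and at most $K^j$ nodes of $T_0$ are led to any one node of $T_j$. So (b) follows from Lemma 2.6.

For (a), let $C_j$ be the largest number of level-$j$ walks through a node. Fix a node, and count the trials that visit it while level $j$ is built.

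The column sums of $Q$ are at most $1$, so in expectation at most $r(\ell+1)$ trials visit it during their fresh steps. By (b), a trial uses a given stored walk of level $i<j$ with probability at most
$$2/|T_{i-1}|\le 2/(K|T_{j-1}|).$$
There are at most $r|T_{j-1}|$ trials, and they are independent. By a Chernoff bound,
$$C_j=O\Big(r\ell+\log^3n\sum_{i<j}C_i\Big).$$
Since $j\le5$, this gives $C_j\le C$.

For (c), call a node of $T_0$ *$j$-good* if it is in the part and valid stored walks lead it to $T_j$. We show by induction on $j$ that all but $O(\theta)|T_0|$ nodes of $T_0$ are $j$-good. This implies (c) by Lemma 2.6, since at most a $1/K$ fraction of the nodes were left out of $T_0$. For $j=0$ the claim follows from the schedule.

Consider the moment when level $j\ge1$ is built. For a starting node $x$, let $\pi_x(y)$ be the probability that a $(j-1)$-trial from $x$ succeeds and ends at $y$. These numbers sum to $1-O(\theta)$, and each is at most $(1+O(\theta))/|T_{j-1}|$.

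The set $T_j$ is a fresh random sample of size at least $K$. By Hoeffding's inequality, w.h.p. $\pi_x(T_j)\ge(1-O(\theta))/K$ for every $x$. So there is a constant $c$ with the following property. While at least $c\theta|T_j|$ nodes of $T_j$ are not full, each trial ends at one of them with probability at least $\theta/K$. In that case, w.h.p. one of the $r$ trials from $x$ does so.

Consequently, either every node of $T_{j-1}$ that is still in the part receives a walk, or at least $(1-c\theta)|T_{j-1}|$ walks are stored. A missing or invalid walk of level $i$ affects at most $K^{i-1}=|T_0|/|T_{i-1}|$ nodes of $T_0$. In both cases, then, all but $O(\theta)|T_0|$ of the $(j-1)$-good nodes become $j$-good.

Until level $j$ is next rebuilt, (a) and the schedule ensure that at most $\theta|T_{i-1}|$ walks of each level $i\le j$ become invalid. This affects only $O(\theta)|T_0|$ further nodes. ∎

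**A repair.** Let $u$ be a broken node. Take any arc $u\to u'$, and note that $u'\ne u$. Repeatedly run a forward $h$-trial from $u'$ and a backward $h$-trial from $u$, until both succeed and end at the same node.

By Lemma 2.7, each of the two trials gives probability at least $1/(2|T_h|)$ to all but an $O(\theta)$ fraction of $T_h$. So they meet with probability $\Omega(1/K^2)$, and w.h.p. $O(K^2\log n)$ attempts suffice. We obtain a walk from $u'$ to $u$. We shorten it to a simple path, close it with the arc $u\to u'$, and rotate the cycle.

A repair takes $\hat O(K^2)$ time and disturbs $O(\ell)$ nodes. Building levels $j,\dots,h$ takes $\hat O(K|T_{j-1}|)$ time, which is $\hat O(K^2)$ per disturbance. New funnels for the smaller sides of splits cost $\hat O(Ks)$ in total. There are $\hat O(sd)$ disturbances altogether. We have thus obtained the following result.

**Theorem 2.8.** *Let $F$ have $m$ edges, minimum degree greater than $\delta\ge n^{1/3}$, and maximum degree at most $D$. W.h.p. we can select a subgraph of $F$, called a cluster, with $s\ge m/(2gD)$ vertices and maximum degree at most $2d$, for some $\delta<d\le2D$.*

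*Under up to $sd/g^3$ adaptively chosen edge deletions, we can maintain a shrinking set $U$ of at least $s/2$ of its vertices, together with a perfect matching on $U$. Every vertex of $U$ has at least $d/g^3$ undeleted cluster edges into $U$. The total time is $\hat O(m+sd\,n^{1/3})$.*

We say that the cluster *covers* $U$, and that it *releases* a vertex when the vertex leaves $U$. In particular, deleting all cluster edges of a vertex releases it. A cluster that has received $sd/g^3$ deletions is *dissolved*, and releases all its vertices.

## 3 The Matching Algorithm

Section 3.1 describes an orientation procedure that produces clusters. Section 3.2 applies it at two thresholds, Section 3.3 matches the remaining vertices, and Section 3.4 bounds the total time.

### 3.1 An anti-reset cascade that may get stuck

Let $H$ be a dynamic graph of maximum degree at most $D$, and let $\delta\ge n^{1/3}$ be a threshold. We keep the edges of $H$ in buckets $0,1,2,\dots$, following [BS80]. A new edge enters bucket $0$. While some bucket $i$ has more than $2^i$ edges, all its edges move to bucket $i+1$. A deleted edge simply leaves its bucket.

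After an insertion, we orient the last receiving bucket from scratch by an anti-reset cascade. Mark all its edges. As long as some vertex has between $1$ and $\delta$ marked edges, orient these edges away from it and unmark them.

If marked edges remain, they form a graph $F$ of minimum degree greater than $\delta$. We apply Theorem 2.8 to $F$, remove the covered vertices from $H$, and resume the cascade.

**Lemma 3.1.** *The procedure keeps all outdegrees at most $3\delta\log n$. It spends amortized $\hat O(1)$ time, including changes of orientation, per edge inserted into $H$. In addition, a cluster with parameters $s,d$ costs $\hat O(sD+sd\,n^{1/3})$ time over its lifetime.*

*Proof.* There are at most $3\log n$ buckets, and a vertex has at most $\delta$ outgoing edges in each. Orienting bucket $i\ge1$ is paid for by the more than $2^{i-1}$ edges that have just moved into it. Each edge moves $O(\log n)$ times. The last claim follows from Theorem 2.8, since $|E(F)|\le2gDs$. ∎

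### 3.2 Two levels of clusters

Let $G$ be the input graph, and set
$$\delta_1=n^{2/3},\qquad \delta_0=n^{1/3},\qquad \Delta_i=3\delta_i\log n,\qquad q=\big\lceil2\sqrt{n\Delta_0}\,\big\rceil=\hat O(n^{2/3}).$$
Every vertex is covered by an *upper* cluster, covered by a *lower* cluster, or *exposed*. A *move* is a change in this status.

Let $G_1$ be the subgraph of $G$ induced by the vertices that no upper cluster covers. We run Lemma 3.1 on $G_1$ with threshold $\delta_1$. The clusters it produces are the upper clusters.

Each vertex $v$ of $G_1$ keeps a list $\mathrm{In}(v)$ of its exposed in-neighbors. A vertex that becomes exposed, or stops being exposed, reports this to its at most $\Delta_1$ out-neighbors.

The list $\mathrm{In}(v)$ may be too long to scan when $v$ becomes exposed. So an exposed vertex $v$ *selects* only $\min\{q,|\mathrm{In}(v)|\}$ of the corresponding edges. If a selected edge drops out of the list, $v$ selects a replacement when one exists. Let $B$ be the graph of selected edges. Its vertices are exposed, and its maximum degree is at most $q+\Delta_1=\hat O(n^{2/3})$.

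We run Lemma 3.1 on $B$ with threshold $\delta_0$. The clusters it produces are the lower clusters. The orientation of $B$ is independent of the orientation of $G_1$.

An update is handled in three steps.

1. If a deleted edge belongs to a cluster, pass the deletion to that cluster. Released vertices become exposed. A vertex released by an upper cluster scans its neighbors and inserts its edges into $G_1$. Apply the update itself to $G_1$ if both endpoints lie there. If a new upper cluster covers a vertex of a lower cluster, delete that vertex's edges from the lower cluster.
2. Bring the lists and selections up to date, performing removals before additions. Apply the resulting changes to $B$. New lower clusters cause further moves and selections, which are queued and handled in the same way.
3. Repair the matching on the exposed vertices, as described next.

Step 2 terminates because it only makes exposed vertices covered. A move causes $\hat O(n^{2/3})$ changes to the lists and to $B$. An insertion, deletion or flip of an edge in $G_1$ causes $O(1)$ such changes.

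### 3.3 Matching the exposed vertices

Call an exposed vertex *crowded* if it selects $q$ edges, and *protected* if it selects at least $q/2$. We maintain a matching $M_0$ of $G$ on the exposed vertices, with two invariants:

- no edge of $B$ joins two free vertices;
- no crowded vertex is free.

An edge of $G$ between exposed vertices either belongs to $B$ or has a crowded endpoint. Hence $M_0$, together with the matchings of the clusters, is a maximal matching of $G$.

Each exposed vertex keeps a list of its free in-neighbors in the orientation of $B$. Reporting a change between free and matched takes $O(\Delta_0)$ time, and so does searching for a free neighbor in $B$.

An edge leaves $M_0$ when it is deleted from $G$, when an endpoint stops being exposed, or by a steal as defined below. It does *not* leave $M_0$ merely because it leaves $B$.

A new edge of $B$ with two free endpoints joins $M_0$. A vertex that has just become free and exposed, or that is free and has just become crowded, searches for a free neighbor in $B$ and matches with it if one exists.

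If a crowded vertex $v$ finds no free neighbor, it *steals* one, as in [NS13]. It draws random selected edges $uv$ until the mate of $u$ is not protected. It then takes $u$ and *evicts* that mate. The evicted vertex is not crowded, so it only searches.

**Lemma 3.2.** *Suppose that $t$ updates cause $k$ moves and $p$ insertions, deletions and flips in $B$. Then w.h.p. $M_0$ is maintained in time $\hat O(p+(t+k)\Delta_0)$.*

*Proof.* The graph $B$ has at most $n\Delta_0$ edges, so at most $2n\Delta_0/q\le q/2$ vertices are protected. The $q$ selected neighbors of a stealing vertex have distinct mates. Each draw therefore succeeds with probability at least $1/2$.

Charge a steal to the event that last made the stealing vertex free and exposed. Each deletion or move is charged $O(1)$ times. If the event was an eviction, or if the vertex has been free since the start, then it has selected at least $q/2$ new edges in the meantime. So there are $O(t+k+p/q)$ steals.

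Every other new match increases $|M_0|$. This quantity is at most $t$, and it decreases only through deletions and moves. Hence the number of searches and reports is also $O(t+k+p/q)$. Each takes $O(\Delta_0)$ time, and $\Delta_0\le q$. Each change in $B$ needs $O(1)$ further operations. ∎

### 3.4 The total update time

Consider a sequence of $t$ updates. We first bound the sum of $sd$ over the clusters.

A dissolved cluster has received $sd/g^3$ deletions. A cluster that survives to the end contains at least $sd/(4g^3)$ edges of the final graph. The final graph has at most $t$ edges, and the surviving clusters cover disjoint vertex sets.

**Upper clusters.** These receive only the adversary's deletions, so $\sum sd=\hat O(t)$. Since $d>n^{2/3}$, we get $\sum s=\hat O(t/n^{2/3})$. A vertex enters and leaves a given cluster at most once, so there are $\hat O(t/n^{2/3})$ moves into or out of upper clusters.

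Each such move inserts or deletes at most $n$ edges of $G_1$. By Lemma 3.1 with $D=n$, the total time spent on $G_1$ and the upper clusters is $\hat O(tn^{1/3})$. This also bounds the number of changes to the orientation of $G_1$.

**Lower clusters.** Besides the adversary's deletions, these receive at most $2d=\hat O(n^{2/3})$ deletions per move into an upper cluster. That is $\hat O(t)$ deletions in total, so again $\sum sd=\hat O(t)$. Since $d>n^{1/3}$, we get $\sum s=\hat O(t/n^{1/3})$.

There are thus $\hat O(t/n^{1/3})$ moves in all. Together with the changes in $G_1$, they cause $\hat O(tn^{1/3})$ changes to the lists and to $B$. By Lemma 3.1 with $D=\hat O(n^{2/3})$, the time spent on $B$ and the lower clusters is $\hat O(tn^{1/3})$.

**Exposed vertices.** By Lemma 3.2, maintaining $M_0$ takes $\hat O(tn^{1/3})$ time.

Choosing $\sigma$ small enough in terms of $\epsilon$ yields our main result.

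**Theorem 3.3.** *For every constant $\epsilon>0$, there is a randomized algorithm that explicitly maintains a maximal matching of an initially empty $n$-vertex graph against an adaptive adversary. With high probability, it handles any sequence of $t=\mathrm{poly}(n)$ edge insertions and deletions correctly in total time $O(n+t\,n^{1/3+\epsilon})$.*

## Appendix

## A More on Dynamic Matching and the Tools Used

Approximate matchings are known to be easier against adaptive adversaries. For example, a $(2+\epsilon)$-approximation can be maintained deterministically in polylogarithmic time [BHN16], but this does not give maximality. For maximal independent sets, a conditional separation between the two kinds of adversary is known [BBFKS26]. Recent work has reduced the cost of dynamic orientation below $\log n$; see [HW26]. It does not remove the linear dependence on $\alpha$ in the application to matching.

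The closest earlier work is [BBKS25, CKS26], which also exploits nearly regular subgraphs to keep most high-degree vertices matched. Our clusters keep a slowly changing vertex set *entirely* matched. Assigning vertices to levels that trade the cost of a change against its frequency goes back to [BGS11].

Several ingredients of Section 2 have precedents.

- Almost regular subgraphs of dense graphs go back to [ES70], and regularization by random deletions is used in [CJMM25].
- Alternating random walks in regular bipartite graphs are from [GKK10].
- Lemma 2.6 follows the standard treatment of non-reversible chains [Mih89].
- The funnel is in the spirit of the hierarchical routing and short-path structures for expanders in [GKS17, CK19].
- Expander methods were applied to decremental approximate matching in [BPS20].
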